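\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Transport noise restores uniqueness for nonlinear continuity equations with Borel velocity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A continuity equation whose velocity depends on the solution is perturbed by a Brownian translation. The velocity is only bounded and Borel in space, so the unperturbed equation is ill posed. We prove that the noise makes all such equations well posed if and only if the modulus of continuity of the velocity with respect to the solution, in the Wasserstein distance, satisfies Osgood's condition. The argument also gives the mean field limit, and the well-posedness of the 2D Euler equation with H\"older coefficients in a bounded measurable background flow.
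\end{abstract}

\section{Introduction}

We study the nonlinear stochastic continuity equation in $\R^d$
\begin{equation}
d\mu_t+\dv\big(b(t,x,\mu_t)\,\mu_t\big)dt+\sigma\nabla\mu_t\circ dW_t=0,\qquad t\in[0,T], \label{eq}
\end{equation}
where $\mu_t$ is a probability measure, $W$ is a Brownian motion in $\R^d$ and $\sigma\in\R$. The equation describes a continuum of interacting particles in an irregular medium, all shaken by the same noise. There is no individual noise, hence no diffusion: a point mass is never smoothed. The velocity $b$ is bounded and Borel, with no regularity in $x$. Its dependence on the solution is measured by a concave modulus of continuity $\kappa$:
\begin{equation}
|b(t,x,\mu)-b(t,x,\nu)|\le\kappa\big(\W_2(\mu,\nu)\big)\qquad\text{for all }t,x,\mu,\nu. \label{mod}
\end{equation}
A typical example, with $\kappa$ linear, is the nonlocal conservation law with discontinuous flux, $b=F(t,x,V*\mu(x))$. Here $V$ is Lipschitz, and $F$ is bounded, Borel, and uniformly Lipschitz in its last variable.

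When $b$ does not depend on $\mu$, noise is known to restore uniqueness, both for the characteristics \cite{Ver,Davie} and for the transport equation \cite{FGP}. Flandoli, Gubinelli and Priola \cite{FGP} posed the problem of extending this to velocities which depend on the solution. The obstacle is that such a velocity is random and may follow the Brownian motion, cancelling its effect. For the class (\ref{mod}) we give a complete answer. Recall that $\kappa$ is an \emph{Osgood} modulus if $\int_0^1dr/\kappa(r)=\infty$; the other definitions are in Section \ref{notations}.

\begin{theorem}\label{thm1}
i) If $\sigma=0$, or if $\kappa$ is not Osgood, there is a bounded continuous $b$ satisfying (\ref{mod}) for which (\ref{eq}) has two solutions starting from $\delta_0$.

ii) If $\sigma\neq0$ and $\kappa$ is Osgood, then for every bounded Borel $b$ satisfying (\ref{mod}) and every $\mu_0\in\mathcal P_2(\R^d)$, equation (\ref{eq}) has exactly one solution. It depends continuously on $\mu_0$. When $\kappa$ is linear, there are $C,\theta>0$ such that
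\[
\E\sup_{t\le T}\W_2(\mu_t,\mu_t')^2\le C\,\W_2(\mu_0,\mu_0')^{2\theta}\qquad\text{whenever }\W_2(\mu_0,\mu'_0)\le1 .
\]
\end{theorem}

The question in \cite{FGP} came from fluid dynamics, and the proof reaches singular interactions of Biot--Savart type. On the torus $\T^2$, take the vorticity equation
\begin{equation}
d\xi+(v+\nabla^\perp\psi)\cdot\nabla\xi\,dt+\sigma\nabla\xi\circ dW=0,\qquad \dv(A\nabla\psi)=\xi. \label{euler}
\end{equation}
The matrix $A(x)$ is symmetric, uniformly elliptic and of class $C^\alpha$ for some $\alpha\in(0,1)$. The background flow $v(t,x)$ is deterministic, bounded, Borel and divergence-free. For $v=0$ and $\sigma=0$, this includes the Euler equation for a H\"older metric of unit determinant. Even then the velocity is in general only $C^\alpha$, so Yudovich's argument \cite{Yud} does not apply.

\begin{theorem}\label{thm2}
i) If $\sigma=0$, for every $A$ there is a $v$ for which (\ref{euler}) has two bounded solutions starting from $\xi_0=0$.

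ii) If $\sigma\ne0$, for every $A$, every $v$ and every $\xi_0\in L^\infty(\T^2)$ of zero mean, (\ref{euler}) has exactly one bounded solution.
\end{theorem}

The closest earlier result we know is due to Olivera \cite{Oli}. It concerns the nonlocal conservation law above in dimension one, with a smooth kernel, data in $L^1\cap L^2$, and further integrability and differentiability assumptions on $F$. Theorem \ref{thm1} holds in every dimension and for measure data, and identifies the exact condition on the nonlinearity. For Lipschitz or smoother coefficients, equations like (\ref{eq}) are treated in \cite{CF,CG}, and Yudovich's theorem with smooth transport noise is proved in \cite{BFM}; in these works the noise is not what produces uniqueness. Measurable drifts can be handled when each particle has its own nondegenerate noise, see \cite{HSS}. Cardaliaguet and Jourdain \cite{CJ} study regularization by an additive common noise when the interaction is only through the mean of $\mu_t$. Uniqueness by noise is also known for some local conservation laws with Sobolev coefficients \cite{GM}, and for the 2D Euler equation under an infinite dimensional, spatially rough noise \cite{CM}. Prescribed random drifts have been approached by Malliavin calculus \cite{DR,Zhao}; in \cite{Zhao} both the drift and its Malliavin derivative must be H\"older continuous in space. Finally, boundedness of $b$ cannot be relaxed to negative H\"older regularity, already for a single characteristic \cite{HR}.

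Our only deep input is an estimate of Davie \cite{Davie}. We sum it over dyadic partitions as in the sewing method \cite{Le}, accepting a logarithmic loss at the critical exponent as in \cite{ABLM}. The comparison of two solutions along their characteristics goes back to \cite{Dob,Loe}, and the regularization of a measure solution is the one used for the superposition principle in \cite{AGS}. What makes these tools work in the nonlinear case is a change of frame, explained in Section \ref{picture}.

The noise in this paper is constant in space. It therefore cannot improve an equation which is invariant under translations, and Theorem \ref{thm2} says nothing new when $A$ is constant and $v=0$. Local nonlinearities, and noises which vary in space, are not covered.

\subsection{Notations}\label{notations}

The domain $D$ is $\R^d$ or $\T^d=\R^d/\mathbb Z^d$; functions on $\T^d$ are seen as periodic functions on $\R^d$. We write $\mathcal P_2(D)$ for the probability measures with finite second moment, and $\W_2\le\W_\infty$ for the Wasserstein distances. Thus $\W_\infty(\mu,\nu)\le h$ means that some coupling of $\mu,\nu$ moves no point by more than $h$. The image of $\mu$ under $x\mapsto x+z$ is $\tau_z\mu$. We denote by $P_\eta$ the convolution with the centred Gaussian density $p_\eta$ of covariance $\eta I$.

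A \emph{modulus} is a continuous, concave, nondecreasing function $\kappa$ on $[0,\infty)$ which vanishes exactly at $0$. Concavity gives $\kappa(x)\le\kappa(r)(1+x/r)$ for $r>0$. Hence, for every random variable $Y\geq 0$,
\begin{equation}
\|\kappa(Y)\|_{L^2}\le2\kappa(\|Y\|_{L^2}). \label{jensen}
\end{equation}

We fix a filtered probability space $(\Omega,\F,(\F_t),\mathbb P)$ with the usual conditions and an $(\F_t)$-Brownian motion $W$. The filtration may be the one generated by $W$, so the solutions we construct are probabilistically strong.

\begin{definition}\label{defsol}
A solution of (\ref{eq}) is an adapted $\mathcal P_2(D)$-valued process with weakly continuous paths such that, for every $\varphi\in C_c^\infty(D)$,
\begin{equation}
\langle\mu_t,\varphi\rangle=\langle\mu_0,\varphi\rangle+\int_0^t\Big\langle\mu_s,\,b(s,\cdot,\mu_s)\cdot\nabla\varphi+\frac{\sigma^2}2\Delta\varphi\Big\rangle ds+\sigma\int_0^t\langle\mu_s,\nabla\varphi\rangle\cdot dW_s. \label{weak}
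\end{equation}
A bounded solution of (\ref{euler}) is an adapted, weakly continuous process $\xi_t$ of zero mean, with $|\xi|\le M$ for some constant $M$, which satisfies (\ref{weak}) with $\xi_t\,dx$ in place of $\mu_t$ and $v+\nabla^\perp\psi$ in place of $b$.
\end{definition}

Uniqueness is always meant up to indistinguishability.

\section{Examples of non-uniqueness}

Here we prove part i) of both theorems.

\subsection{Splitting of a point mass}

Let $\kappa$ be a modulus which is not Osgood, and let $\phi(s)=\frac12\operatorname{sgn}(s)\,\kappa(|s|\wedge1)$. Then $|\phi(s)-\phi(s')|\le\kappa(|s-s'|)$. The barycentre is $1$-Lipschitz for $\W_2$, so
\[
b(x,\mu)=\phi\Big(x_1-\int y_1\,\mu(dy)\Big)e_1
\]
satisfies (\ref{mod}). The problem $y'=\phi(y)$, $y(0)=0$, has the zero solution and the positive solution defined by $\int_0^{y(t)}ds/\phi(s)=t$. For either of them, the measure
\[
\mu_t=\tfrac12\delta_{\sigma W_t+y(t)e_1}+\tfrac12\delta_{\sigma W_t-y(t)e_1}
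\]
has barycentre $\sigma W_t$ and satisfies (\ref{weak}), by It\^o's formula. This holds for every $\sigma$.

When $\sigma=0$ the barycentre stays at the origin, so the same measures solve the equation with $b(x)=\phi(x_1)e_1$. This field does not depend on $\mu$, and satisfies (\ref{mod}) for every modulus. Theorem \ref{thm1} i) follows.

\subsection{The Euler equation without noise}

Depauw \cite{Dep} constructed a bounded, periodic, divergence-free field $w$ in the plane and a nonzero bounded periodic weak solution $\zeta$ of $\partial_t\zeta+w\cdot\nabla\zeta=0$ with $\zeta_0=0$. After rescaling, both are defined on $[0,T]\times\T^2$. Solve $\dv(A\nabla\psi_t)=\zeta_t$. The field $\nabla^\perp\psi$ is bounded, by Schauder's estimate \cite[Section 8.11]{GT}. With $v=w-\nabla^\perp\psi$, both $\xi=\zeta$ and $\xi=0$ solve (\ref{euler}) for $\sigma=0$. This proves Theorem \ref{thm2} i).

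\subsection{The view from a particle}\label{picture}

This subsection is informal. Noise restores uniqueness because a Brownian particle sweeps quickly across a rough field and feels only its average. For this, the field must stay almost still during the sweep. The field $b(t,\cdot,\mu_t)$ does not: in a time $\delta$ the measure $\mu_t$ moves by $\sqrt\delta$, as much as the particle. The first example exploits this. It is the nonlinear form of the remark in \cite{FGP} that a function of $x-W_t$ is not regularized.

Seen from one particle $X_t$, however, the others move with bounded speed, because the common noise cancels. So we write the velocity as a function of the position $x$ and of the measure seen from $x$. In the first argument it is only Borel, but this argument is swept by the noise. The second argument is not swept, but it varies slowly, and the velocity has modulus $\kappa$ in it. Averaging takes care of the first, and Osgood's condition of the second.

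\section{The stochastic case: well-posedness}

From now on $\sigma\ne0$. We prove one theorem which contains both positive results.

\begin{condition}\label{cond}
The set $\M$ is either $\mathcal P_2(D)$, or the set of $\mu\in\mathcal P_2(D)$ with density at most $2$. The map $b:[0,T]\times D\times\M\to\R^d$ is Borel and $|b|\le K$; in the second case $\dv_xb=0$. For some Osgood modulus $\kappa$, all $t$ and all $\mu,\nu\in\M$,
\begin{align}
\sup_x|b(t,x,\mu)-b(t,x,\nu)|&\le\kappa(\W_\infty(\mu,\nu))\quad\text{if }\W_\infty(\mu,\nu)<\infty, \label{C1}\\
\|b(t,\cdot,\mu)-b(t,\cdot,\nu)\|_{L^2(\nu)}&\le\kappa(\W_2(\mu,\nu)). \label{C2}
\end{align}
\end{condition}

\begin{theorem}\label{main}
Assume Condition \ref{cond}. For every $\mu_0\in\M$, equation (\ref{eq}) has a unique $\M$-valued solution. Any two solutions satisfy
\[
\Big(\E\sup_{t\le T}\W_2(\mu_t,\mu'_t)^2\Big)^{1/2}\le\Psi\big(\W_2(\mu_0,\mu'_0)\big),
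\]
where $\Psi$ depends only on $d,\sigma,K,T,\kappa$, and $\Psi(\varepsilon)\to\Psi(0)=0$ as $\varepsilon\to0$. If $\kappa(r)\le Cr\log(e/r)$ on $(0,1]$, then $\Psi(\varepsilon)\le C'\varepsilon^\theta$ on $[0,1]$ for some $C',\theta>0$.
\end{theorem}

Since (\ref{mod}) implies (\ref{C1}) and (\ref{C2}), Theorem \ref{thm1} ii) is a special case. Until Section \ref{seceuler}, constants $C$ depend only on $d,\sigma,K,T,\kappa$.

\subsection{Averaging along a path with bounded drift}

Particles are indexed by a probability space $\Theta$ of labels. We work on $\Omega\times\Theta$, with the completed product filtration in which the label is known at time $0$. We still denote this filtration by $(\F_t)$ and the expectation by $\E$. We write $\|\cdot\|$ for the norm of $L^2(\Omega\times\Theta)$.

By a \emph{path} we mean an $\R^d$-valued process
\[
X_t=X_0+\int_0^t\beta_s\,ds+\sigma W_t,\qquad X_0\in L^2(\Theta),\quad\beta\text{ progressive},\quad|\beta|\le K.
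\]
The difference of two paths is $2K$-Lipschitz in time. A random field on $D$ is \emph{known at time $s$} if it is measurable for the product of $\F_s$ with the Borel $\sigma$-field of its other variables.

We use the following estimate \cite[Section 2]{Davie}: for every Borel $g$ on $[0,1]\times\R^d$ with $|g|\le1$, and every $y\in\R^d$,
\begin{equation}
\E\Big|\int_0^1\big[g(u,W_u+y)-g(u,W_u)\big]du\Big|^4\le C|y|^4. \label{davie}
\end{equation}

\begin{lemma}\label{girs}
Let $X$ be a path, let $0<t-s\le1$, and let $g$ be known at time $s$.

i) If $|g|\le1$ and $y,y'$ are $\F_s$-measurable, then
\[
\Big\|\int_s^t\big[g(u,X_u+y)-g(u,X_u+y')\big]du\Big\|\le C\,\|y-y'\|\sqrt{t-s}.
\]

ii) If $g$ does not depend on time, then $\E|g(X_t)|\le C(t-s)^{-d/4}\big(\E\int_D|g|^2dx\big)^{1/2}$.
\end{lemma}

\begin{proof}
By Girsanov's theorem there is an equivalent probability $Q$, equal to the original one on $\F_s$, under which $(X_u-X_s)/\sigma$, $u\in[s,t]$, is a Brownian motion independent of $\F_s$. The density $R$ of the original probability with respect to $Q$ satisfies $\E^Q[R^2|\F_s]\le e^{K^2/\sigma^2}$. Hence $\E[Y|\F_s]\le C\,\E^Q[Y^2|\F_s]^{1/2}$ for $Y\ge0$.

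For i), let $Y$ be the square of the norm of the integral. Conditionally on $\F_s$, (\ref{davie}) and Brownian scaling give $\E^Q[Y^2|\F_s]\le C|y-y'|^4(t-s)^2$. For ii), take $Y=|g(X_t)|$ and bound the Gaussian density on $D$ by $C(t-s)^{-d/2}$.
\end{proof}

Next we let the shift vary in time. Given two paths $X,X'$ and an interval $I$ of length $|I|\le1$, put $Z=X'-X$ and
\[
w_I(\delta)=\sup\{\|Z_u-Z_v\|:u,v\in I,\ |u-v|\le\delta\},\qquad\Sigma_I=\int_0^{|I|}w_I(\delta)\,\delta^{-3/2}d\delta .
\]
Since $w_I(\delta)\le2K\delta$, the number $\Sigma_I$ is finite.

\begin{lemma}\label{sew}
If $[s,t]\subset I$ and $g$ is known at time $s$, with $|g|\le1$, then
\[
\Big\|\int_s^t\big[g(u,X'_u)-g(u,X_u)\big]du\Big\|\le C\big(\|Z_s\|\sqrt{t-s}+(t-s)\Sigma_I\big).
\]
\end{lemma}

\begin{proof}
We have $P_\eta g\to g$ almost everywhere in $x$ as $\eta\to0$. By Lemma \ref{girs} ii), for $u>s$ the convergence holds almost surely at $X_u$ and at $X'_u$. We may therefore assume that $g$ is continuous in $x$.

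Divide $[s,t]$ into intervals of length $\delta_j=2^{-j}(t-s)$. Let $[u]_j$ be the left endpoint of the one containing $u$, and set
\[
Y_j=\int_s^t\big[g(u,X_u+Z_{[u]_j})-g(u,X_u)\big]du .
\]
Then $Y_j$ converges in $L^2$ to the integral we want to bound. Lemma \ref{girs} i) gives $\|Y_0\|\le C\|Z_s\|\sqrt{t-s}$. The difference $Y_j-Y_{j-1}$ is a sum of $2^{j-1}$ terms of the form
\[
\int_v^{v+\delta_j}\big[g(u,X_u+Z_v)-g(u,X_u+Z_{v-\delta_j})\big]du .
\]
By the same lemma, $\|Y_j-Y_{j-1}\|\le C(t-s)\,w_I(\delta_j)\delta_j^{-1/2}$. Since $w_I$ is nondecreasing, $\sum_{j\ge1}w_I(\delta_j)\delta_j^{-1/2}\le C\Sigma_I$.
\end{proof}

\subsection{The stability estimate}

\begin{definition}
An environment is an adapted $\M$-valued process $\lambda$ on $\Omega$ such that, almost surely,
\[
\W_\infty(\tau_{-\sigma W_t}\lambda_t,\ \tau_{-\sigma W_s}\lambda_s)\le K|t-s|\qquad\text{for all }s,t .
\]
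Its velocity field is $f(t,x)=b(t,x,\lambda_t)$.
\end{definition}

The following proposition is the core of the paper. It controls the $L^2$ norm of the distance between two paths, which is the quantity seen by the nonlinearity.

\begin{proposition}\label{stab}
Let $f$ be the velocity field of an environment $\lambda$. Let $X,X'$ be paths, $Z=X'-X$ and $m(t)=\sup_{s\le t}\|Z_s\|$. Suppose that
\[
Z_t=Z_0+\int_0^t\big[f(u,X'_u)-f(u,X_u)+N_u\big]du,\qquad\|N_u\|\le2\kappa(m(u))+e(u),
\]
and let $\varepsilon=\|Z_0\|+\|e\|_{L^2(0,T)}$. Then $\big\|\sup_{t\le T}|Z_t|\big\|\le\Psi(\varepsilon)$, with $\Psi$ as in Theorem \ref{main}.
\end{proposition}

\begin{proof}
\textbf{Step 1} (change of frame). Let $\tilde\lambda_t=\tau_{-X_t}\lambda_t$ be the environment seen from $X$. Since $X-\sigma W$ is $K$-Lipschitz, $\W_\infty(\tilde\lambda_t,\tilde\lambda_s)\le2K|t-s|$. The set $\M$ is invariant under translations, so we may define
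\[
g^s(u,x)=b(u,x,\tau_x\tilde\lambda_s).
\]
This field is known at time $s$ and bounded by $K$. We have $\tau_{X_u}\tilde\lambda_u=\lambda_u$ and $\tau_{X'_u}\tilde\lambda_u=\tau_{Z_u}\lambda_u$. Hence (\ref{C1}) gives
\begin{equation}
\begin{gathered}
g^u(u,X_u)=f(u,X_u),\qquad|g^u(u,X'_u)-f(u,X'_u)|\le\kappa(|Z_u|),\\
|g^t-g^s|\le\kappa(2K|t-s|)\quad\text{everywhere}.
\end{gathered}\label{frame}
\end{equation}

\textbf{Step 2} (increments on a short interval). For $r\in(0,1]$ put $\bar\kappa(r)=\kappa(r)+r\log(e/r)$. Fix such an $r$ with $r\ge\varepsilon$, and an interval $I=[t_0,t_0+h]\subset[0,T]$ with
\begin{equation}
m(t_0+h)\le r,\qquad h\le c\,\frac r{\bar\kappa(r)}. \label{window}
\end{equation}
The constant $c\le1$ will be chosen in Step 3, and the constants $C$ do not depend on it. Note that $h\le c$.

Let $[s,t]\subset I$, $\delta=t-s$ and $s_i=s+ir$. For $u\in[s,t)$ define
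\[
G(u,x)=g^s(u,x)+\sum_{i\ge1,\ s_i<t}1_{\{u\ge s_i\}}\,(g^{s_i}-g^{s_{i-1}})(u,x).
\]
Thus $G=g^{s_i}$ for $s_i\le u<s_{i+1}$. By (\ref{frame}) and (\ref{jensen}), replacing $f$ by $G$ in $f(u,X'_u)-f(u,X_u)$ produces an error of norm at most $C\kappa(r)$.

The $i$-th term of the sum is known at time $s_i$ and bounded by $C\kappa(r)$. There are at most $h/r$ such terms. By (\ref{window}), the bounds of all the terms of $G$ add up to at most $K+C\kappa(r)h/r\le C$. We apply Lemma \ref{sew} to each term, on the interval $[s_i,t]$. We also have $\int_s^t\|N_u\|du\le2\delta\kappa(r)+r\sqrt\delta$. Altogether,
\begin{equation}
w_I(\delta)\le C\big(r\sqrt\delta+\delta\Sigma_I+\delta\kappa(r)\big),\qquad\delta\le h. \label{incr}
\end{equation}

\textbf{Step 3} (time needed to double). In the integral defining $\Sigma_I$, use $w_I(\delta)\le2K\delta$ for $\delta\le r^2$ and (\ref{incr}) for $\delta>r^2$. This gives
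\[
\Sigma_I\le Cr\log(e/r)+C\sqrt h\,\big(\Sigma_I+\kappa(r)\big).
\]
For $c$ small we absorb $\Sigma_I$ on the left and obtain $\Sigma_I\le C\bar\kappa(r)$. Then (\ref{incr}) and (\ref{window}) give $w_I(h)\le C(\sqrt c+c)r$. We fix $c$ so that this is at most $r/4$. We have shown that (\ref{window}) implies $m(t_0+h)\le m(t_0)+r/4$. So the continuous nondecreasing function $m$ needs a time at least $c\,r/\bar\kappa(r)$ to grow from $r/2$ to $r$.

\textbf{Step 4} (sum over the scales). Let $a_k=2^{-k}/\bar\kappa(2^{-k})$. By Step 3, for integers $0\le k_0\le k_1$,
\begin{equation}
\varepsilon\le2^{-k_1-1}\ \text{ and }\ m(T)\ge2^{-k_0}\qquad\Longrightarrow\qquad c\sum_{k=k_0}^{k_1}a_k\le T. \label{sum}
\end{equation}
We claim that $\sum a_k=\infty$. We have $1/a_k=L_k+1+k\log2$, where $L_k=2^k\kappa(2^{-k})$. The sequence $L_k$ is nondecreasing by concavity, and $\sum1/L_k=\infty$ by Osgood's condition. If $L_k\ge k$ for all large $k$, then eventually $a_k\ge1/(3L_k)$. Otherwise $L_k<k$ for infinitely many $k$, and for each of them $\sum_{k/2\le j\le k}a_j\ge1/6$. The claim holds in both cases.

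It follows from (\ref{sum}) that $m(T)$ is bounded by a function of $\varepsilon$ which vanishes at $0$ and tends to $0$ with $\varepsilon$. If $\kappa(r)\le Cr\log(e/r)$, then $a_k\ge C^{-1}/(k+1)$, and the conclusion of (\ref{sum}) forces $k_0+1\ge\theta(k_1+2)$ for some $\theta\in(0,1)$. Since always $m(T)\le\varepsilon+2KT$, this gives $m(T)\le C\varepsilon^\theta$ for $\varepsilon\le1$.

Finally, $Z$ is $2K$-Lipschitz in time. Comparing it with its values on a grid of mesh $T/j$, we get
\[
\Big\|\sup_{t\le T}|Z_t|\Big\|\le\sqrt{j+1}\;m(T)+2KT/j\qquad\text{for all }j\ge1 .
\]
Optimizing in $j$ gives the statement, with $2\theta/3$ in place of $\theta$.
\end{proof}

\subsection{Characteristics in a given environment}

In this subsection $\lambda$ is an environment and $f$ is its velocity field.

\begin{lemma}\label{moll}
As $\eta\to0$, $\E\int_0^T|f-P_\eta f|(t,X_t)\,dt\to0$, uniformly over paths $X$ with $\|X_0\|$ bounded.
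\end{lemma}

\begin{proof}
Fix a small $\delta>0$. For $t\ge\delta$, the field $f^\delta(t,\cdot)=b(t,\cdot,\lambda_{t-\delta})$ is known at time $t-\delta$. By (\ref{C1}), it differs from $f(t,\cdot)$ by at most $\kappa(K\delta+|\sigma||W_t-W_{t-\delta}|)$. Let $B_R$ be the ball of radius $R$ centred at $0$. By Jensen's inequality and Lemma \ref{girs} ii), the quantity to be estimated is at most
\begin{multline*}
2K\delta+2T\kappa\big(K\delta+|\sigma|\sqrt{d\delta}\big)+2K\,\E\int_0^T1_{\{|X_t|>R\}}dt\\
+C\delta^{-d/4}\int_\delta^T\Big(\E\int_{B_R}|f^\delta-P_\eta f^\delta|^2dx\Big)^{1/2}dt .
\end{multline*}
On the torus we replace $B_R$ by $D$ and omit the third term. The last term does not involve $X$, and tends to $0$ with $\eta$ by dominated convergence. We then let $R\to\infty$ and $\delta\to0$.
\end{proof}

For a path $X$ and fixed $\omega\in\Omega$, let $\Lambda_t(X)$ be the law on $D$ of $X_t(\omega,\cdot)$ as a random variable on $\Theta$. If $\Lambda(X)$ takes values in $\M$, it is an environment: one couples two times through the label.

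\begin{lemma}\label{linear}
For every $X_0\in L^2(\Theta)$ there is a unique path with
\begin{equation}
X_t=X_0+\int_0^tf(s,X_s)\,ds+\sigma W_t. \label{sde}
\end{equation}
If $\Lambda_0(X)\in\M$, then almost surely $\Lambda_t(X)\in\M$ for all $t$.
\end{lemma}

\begin{proof}
Uniqueness is Proposition \ref{stab} with $\varepsilon=0$. Let $X^\eta$ solve (\ref{sde}) with the Lipschitz drift $P_\eta f$. It solves (\ref{sde}) itself up to the additional drift $(P_\eta f-f)(t,X_t^\eta)$. This term is bounded, so by Lemma \ref{moll} it tends to $0$ in $L^2([0,T]\times\Omega\times\Theta)$. By Proposition \ref{stab}, $X^\eta$ converges in $L^2(\Omega\times\Theta;C([0,T];\R^d))$. The limit $X$ is adapted and $X-\sigma W$ is $K$-Lipschitz, so $X$ is a path.

By Lemma \ref{moll}, we can replace $f$ by a fixed $P_{\eta'}f$ along $X$ and along all the $X^\eta$, with a uniformly small error. Hence $\int_0^tf(s,X^\eta_s)ds\to\int_0^tf(s,X_s)ds$ in $L^1$, and $X$ solves (\ref{sde}).

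The last assertion needs a proof only for the second choice of $\M$. In that case $P_\eta f$ is divergence-free, so its flow preserves Lebesgue measure and $\Lambda_t(X^\eta)\le2\,dx$. This bound passes to the limit.
\end{proof}

\subsection{Existence and uniqueness}

Theorem \ref{main} will follow from two lemmata. The first builds a solution from characteristics, and the second shows that every solution arises in this way. We shall use the following consequence of (\ref{C2}). Let $X,X'$ be paths whose laws lie in $\M$. For fixed $\omega$ we have $\W_2(\Lambda_t(X),\Lambda_t(X'))\le\|X'_t-X_t\|_{L^2(\Theta)}$. Therefore, by (\ref{jensen}),
\begin{equation}
\big\|b(t,X'_t,\Lambda_t(X'))-b(t,X'_t,\Lambda_t(X))\big\|\le2\kappa(\|X'_t-X_t\|). \label{force}
\end{equation}

\begin{lemma}\label{exist}
For every $X_0\in L^2(\Theta)$ with law in $\M$, there is a unique path $X$ with laws in $\M$ such that
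\begin{equation}
X_t=X_0+\int_0^tb(s,X_s,\Lambda_s(X))\,ds+\sigma W_t. \label{mkv}
\end{equation}
Two such paths satisfy $\|\sup_t|X'_t-X_t|\|\le\Psi(\|X'_0-X_0\|)$, and $\Lambda(X)$ solves (\ref{eq}).
\end{lemma}

\begin{proof}
\textbf{Step 1} (stability). Apply Proposition \ref{stab} with $\lambda=\Lambda(X)$. By (\ref{force}) we may take $e=0$. This proves the estimate, and hence uniqueness.

\textbf{Step 2} (delayed interaction). For $n\geq1$ let $t_n=(t-1/n)^+$. Let $X^n$ solve (\ref{sde}) in the environment
\[
\lambda^n_t=\tau_{\sigma(W_t-W_{t_n})}\Lambda_{t_n}(X^n).
\]
On $[0,i/n]$ this environment involves $X^n$ only up to time $(i-1)/n$. So Lemma \ref{linear} defines $X^n$ by induction on $i$, with laws in $\M$. We have $\W_\infty(\lambda_t^n,\Lambda_t(X^n))\le K/n$. By (\ref{C1}), $X^n$ solves (\ref{mkv}) up to an additional drift bounded by $\kappa(K/n)$.

\textbf{Step 3} (the limit). Apply Proposition \ref{stab} to $X^n$ and $X^{n'}$, with $\lambda=\Lambda(X^n)$. By (\ref{force}) we may take $e=\kappa(K/n)+\kappa(K/n')$. Thus $X^n$ converges to a path $X$, whose laws lie in $\M$. Let $\tilde X$ solve (\ref{sde}) in the environment $\Lambda(X)$. By (\ref{force}),
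\[
\|b(t,X^n_t,\lambda^n_t)-b(t,X^n_t,\Lambda_t(X))\|\le\kappa(K/n)+2\kappa(\|X^n_t-X_t\|)\longrightarrow0
\]
uniformly in $t$. Proposition \ref{stab} now gives $X^n\to\tilde X$. Hence $X=\tilde X$, which is (\ref{mkv}). It\^o's formula for $\varphi(X_t)$, integrated over $\Theta$ by the stochastic Fubini theorem, gives (\ref{weak}).
\end{proof}

\begin{lemma}\label{repr}
Let $\mu$ be an $\M$-valued solution of (\ref{eq}). Let $X_0\in L^2(\Theta)$ have law $\mu_0$ on $D$, and assume that $\Theta$ carries a standard Gaussian vector $\gamma$ independent of $X_0$. Then $\mu=\Lambda(X)$, where $X$ is the solution of (\ref{mkv}).
\end{lemma}

\begin{proof}
Put $f(t,x)=b(t,x,\mu_t)$. We do not yet know that $\mu$ is an environment.

\textbf{Step 1} (removing the noise). By a cutoff argument, (\ref{weak}) holds for $\varphi_k(x)=e^{ik\cdot x}$, with $k\in\R^d$, or $k\in2\pi\mathbb Z^d$ on the torus. It\^o's product rule gives
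\[
d\big(e^{-i\sigma k\cdot W_t}\langle\mu_t,\varphi_k\rangle\big)=e^{-i\sigma k\cdot W_t}\langle\mu_t,f\cdot\nabla\varphi_k\rangle\,dt .
\]
By continuity in $k$, this holds for all $k$ outside a single null set. By Fourier inversion, $\nu_t=\tau_{-\sigma W_t}\mu_t$ is almost surely a distributional solution of
\[
\partial_t\nu+\dv\big(f(t,\cdot+\sigma W_t)\,\nu\big)=0 .
\]

\textbf{Step 2} (regularization). For $\epsilon>0$ let $q^\epsilon(t,\cdot)=P_\epsilon(f\mu_t)/P_\epsilon\mu_t$. This field is progressive and bounded by $K$. For fixed $\omega$ it is locally Lipschitz in $x$, uniformly in $t$, because the denominator is positive and continuous in $(t,x)$. The density $P_\epsilon\nu_t$ solves the continuity equation with velocity $q^\epsilon(t,\cdot+\sigma W_t)$. A probability solution of a continuity equation with bounded, locally Lipschitz velocity is the image of its initial value under the flow \cite[Proposition 8.1.8]{AGS}. Therefore the path
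\[
X^\epsilon_t=X_0+\sqrt\epsilon\,\gamma+\int_0^tq^\epsilon(s,X^\epsilon_s)\,ds+\sigma W_t
\]
satisfies $\Lambda_t(X^\epsilon)=P_\epsilon\mu_t$. In particular $\W_\infty(P_\epsilon\nu_t,P_\epsilon\nu_s)\le K|t-s|$. Since $\W_\infty$ is weakly lower semicontinuous, letting $\epsilon\to0$ shows that $\mu$ is an environment.

\textbf{Step 3} (Lemma \ref{moll} for $\mu$). We claim that
\begin{equation}
\E\int_0^T\langle\mu_t,|f-P_\eta f|\rangle\,dt\longrightarrow0\qquad\text{as }\eta\to0. \label{mollmu}
\end{equation}
Fix $0<t-s\le1$, and consider the measure $\mathbb P(d\omega)\,P_\epsilon\mu_t(dx)$ on $\Omega\times D$, restricted to $\F_s\otimes\mathcal B(D)$. Lemma \ref{girs} ii), applied to $X^\epsilon$, says that it has a density of norm at most $C(t-s)^{-d/4}$ in $L^2(\mathbb P\otimes dx)$. By weak compactness in $L^2$, the same is true of $\mathbb P(d\omega)\mu_t(dx)$. Thus Lemma \ref{girs} ii) holds with $\E\langle\mu_t,|g|\rangle$ on the left, for fields $g$ independent of the label. On $\R^d$ we also have $\sup_t\E\langle\mu_t,|x|^2\rangle<\infty$, since $\mu$ is an environment. These are the only two properties of $X$ used in the proof of Lemma \ref{moll}, so that proof gives (\ref{mollmu}).

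\textbf{Step 4} (identification). The path $X^\epsilon$ has drift $f(t,X^\epsilon_t)+N^\epsilon_t$, where $N_t^\epsilon=(q^\epsilon-f)(t,X_t^\epsilon)$. For fixed $\omega$ and any $\eta>0$, the mean of $|N^\epsilon_t|$ over $\Theta$ equals
\begin{align*}
\int_D\big|P_\epsilon(f\mu_t)-f\,P_\epsilon\mu_t\big|\,dx
&\le\int_D\int_{\R^d}|f(t,y)-f(t,y+z)|\,p_\epsilon(z)\,dz\,\mu_t(dy)\\
&\le\langle\mu_t+P_\epsilon\mu_t,\,|f-P_\eta f|\rangle+C\sqrt{\epsilon/\eta}.
\end{align*}
Integrate in $t$ and $\omega$. Let $\epsilon\to0$ and then $\eta\to0$, using (\ref{mollmu}) and Lemma \ref{moll} for $X^\epsilon$. Since $N^\epsilon$ is bounded, we obtain $N^\epsilon\to0$ in $L^2([0,T]\times\Omega\times\Theta)$. By Proposition \ref{stab}, $X^\epsilon$ converges to the solution $X$ of (\ref{sde}) in the environment $\mu$. Hence $\Lambda_t(X)=\lim_\epsilon P_\epsilon\mu_t=\mu_t$, and $X$ solves (\ref{mkv}).
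\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Existence follows from Lemma \ref{exist}. Given two solutions $\mu,\mu'$, choose $\Theta$ carrying $X_0,X'_0$ with laws $\mu_0,\mu'_0$ on $D$ and $\|X'_0-X_0\|=\W_2(\mu_0,\mu'_0)$, together with an independent Gaussian vector. By Lemma \ref{repr}, $\W_2(\mu_t,\mu'_t)\le\|X'_t-X_t\|_{L^2(\Theta)}$, where $X,X'$ solve (\ref{mkv}). The estimate of Lemma \ref{exist} gives stability and uniqueness.
\end{proof}

The function $\Psi$ does not depend on the space of labels, so the mean field limit follows.

\begin{corollary}
In the setting of Theorem \ref{thm1} ii), the particle system
\[
dX^i_t=b(t,X^i_t,\mu^n_t)\,dt+\sigma\,dW_t,\qquad\mu^n_t=\frac1n\sum_{j=1}^n\delta_{X^j_t},\qquad i=1,\dots,n,
\]
has a unique solution from any initial positions. For every solution $\mu$ of (\ref{eq}),
\[
\Big(\E\sup_{t\le T}\W_2(\mu^n_t,\mu_t)^2\Big)^{1/2}\le\Psi\big(\W_2(\mu^n_0,\mu_0)\big).
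\]
\end{corollary}

\begin{proof}
The system is (\ref{mkv}) with $\Theta=\{1,\dots,n\}$ and the uniform measure. By Lemma \ref{exist} it is well posed and $\mu^n$ solves (\ref{eq}). Apply Theorem \ref{main}.
\end{proof}

\subsection{The Euler equation with H\"older coefficients}\label{seceuler}

Let $D=\T^2$, let $\M$ be the set of probability measures with density at most $2$, and fix $M>0$. We identify measures with their densities and set
\[
b(t,x,\mu)=v(t,x)+\nabla^\perp\psi_\mu(x),\qquad\dv(A\nabla\psi_\mu)=M(\mu-1).
\]
This field is divergence-free, so constants solve the corresponding linear equation. Therefore $\xi$ is a solution of (\ref{euler}) with $|\xi|\le M$ if and only if $\mu=1+\xi/M$ is an $\M$-valued solution of (\ref{eq}). Any two bounded solutions have a common bound $M$. So Theorem \ref{thm2} ii) follows from Theorem \ref{main} and the next lemma, in which constants depend on $A$ and $M$.

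\begin{lemma}
This field $b$ satisfies Condition \ref{cond}, with $\kappa(r)=Cr\log(e/r)$ for $r\le1$ and $\kappa(r)=C$ for $r\ge1$.
\end{lemma}

\begin{proof}
By Schauder's estimate \cite[Section 8.11]{GT}, $\nabla\psi_\mu$ is bounded in $C^\alpha$, uniformly in $\mu\in\M$. By compactness, the map $\mu\mapsto\nabla\psi_\mu\in C(\T^2)$ is continuous. So $b$ is bounded and Borel. Fix $\mu\neq\nu$ in $\M$ and let $\psi=\psi_\mu-\psi_\nu$.

\textbf{Step 1} (the $L^2$ bound). This is the estimate of Loeper \cite{Loe}. If $H$ is the Hardy--Littlewood maximal function of $|\nabla\psi|$, then $|\psi(x)-\psi(y)|\le C\operatorname{dist}(x,y)(H(x)+H(y))$. Integrate this against an optimal coupling, and use $\mu,\nu\le2$ and $\|H\|_{L^2}\le C\|\nabla\psi\|_{L^2}$. By ellipticity,
\[
\|\nabla\psi\|_{L^2}^2\le C|\langle\mu-\nu,\psi\rangle|\le C\,\W_2(\mu,\nu)\|\nabla\psi\|_{L^2}.
\]
Thus $\|\nabla\psi\|_{L^2}\le C\,\W_2(\mu,\nu)$, which gives (\ref{C2}).

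\textbf{Step 2} (a bounded flux). Let $h=\W_\infty(\mu,\nu)<1$. We claim that $\mu-\nu=\dv F$ with $|F|\le Ch$. Let $\chi\le Ch^{-2}$ be a smooth probability density supported in the ball of radius $h$. Then
\[
\mu-\mu*\chi=\dv\int\!\!\int_0^1z\,\mu(\cdot-sz)\,ds\,\chi(z)\,dz ,
\]
and the field on the right is bounded by $2h$. The same holds for $\nu$. Next, take a probability measure $\pi(dx,dz)$ under which $x$ has law $\mu$, $x+z$ has law $\nu$, and $|z|\le h$. With $\chi$ periodized,
\[
(\mu-\nu)*\chi=\dv\int\!\!\int_0^1z\,\chi(\cdot-x-sz)\,ds\,\pi(dx,dz).
\]
At a point $y$, this last field is bounded by $Ch^{-1}\mu(B(y,2h))\le Ch$. The claim follows. Note also that $|\dv F|\le2$.

\textbf{Step 3} (freezing the coefficient). Fix $x_0$ and let $A_0=A(x_0)$, so that
\[
\dv(A_0\nabla\psi)=M\dv F+\dv\big((A_0-A)\nabla\psi\big).
\]
Let $\Gamma$ be the fundamental solution of $\dv(A_0\nabla\,\cdot)$ in $\R^2$, and let $k_\eta=\nabla\Delta P_\eta\Gamma$. Since $\nabla\Gamma$ is homogeneous of degree $-1$ and smooth away from $0$,
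\[
|k_\eta(y)|\le C(\sqrt\eta+|y|)^{-3},\qquad|\nabla k_\eta(y)|\le C(\sqrt\eta+|y|)^{-4}.
\]
Both kernels are integrable on $\R^2$. Comparing Fourier coefficients, we find $\Delta P_\eta\nabla\psi=k_\eta*\dv(A_0\nabla\psi)$. In the term with $F$ we may leave the divergence on $F$ or move it to the kernel. In the other term we move it to the kernel and use $|A_0-A(x_0-y)|\le C|y|^\alpha$. The result is
\[
|\Delta P_\eta\nabla\psi(x_0)|\le C\min\big(\eta^{-1/2},\,h\eta^{-1}\big)+C\eta^{\alpha/2-1}\|\nabla\psi\|_\infty ,
\]
with $C$ independent of $x_0$. For $\eta_0\le1$, insert this bound in the identity
\[
\nabla\psi=P_{\eta_0}\nabla\psi-\frac12\int_0^{\eta_0}\Delta P_\eta\nabla\psi\,d\eta .
\]
By Step 1, $\|P_{\eta_0}\nabla\psi\|_\infty\le C\eta_0^{-1/2}h$. Hence
\[
\|\nabla\psi\|_\infty\le C\eta_0^{-1/2}h+Ch\log(e/h)+C\eta_0^{\alpha/2}\|\nabla\psi\|_\infty .
\]
A small $\eta_0$, independent of $h$, lets us absorb the last term. This proves (\ref{C1}).
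\end{proof}

\end{document}
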